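\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\La}{\Lambda}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Tor}{\operatorname{Tor}\nolimits}
\newcommand{\Rep}{\operatorname{Rep}\nolimits}
\newcommand{\Coker}{\operatorname{Coker}\nolimits}
\newcommand{\cx}{\operatorname{cx}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Twisted periodicity without finite generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a module over a finite dimensional algebra has complexity
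at most one precisely when its syzygies follow an orbit in an algebraic
family whose generic member is periodic up to a twist. No finite
generation hypothesis is needed. A bounded Betti sequence is periodic
outside a set of density zero. This set can be infinite in positive
characteristic, and its finiteness over the complex numbers is
equivalent to the dynamical Mordell--Lang conjecture. Finally, we
construct periodic modules with nonconstant Betti numbers over
commutative Artin Gorenstein local rings, which answers questions of
Ramras and Avramov in the negative.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this paper we study how much periodicity is forced on a minimal
projective resolution by boundedness alone. Bergh proved in
\cite[Propositions 4.5 and 4.6]{Bergh} that a module of complexity one
is eventually periodic up to a twist by a power of an automorphism
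$\psi$, provided its cohomology is finitely generated over a suitable
Noetherian subalgebra of the $\psi$-twisted Hochschild cohomology ring.
The twist is needed, as is shown by the examples in \cite{GP} and
\cite{LS}. By Enomoto's recent counterexample to the periodicity
conjecture \cite{Enomoto}, it is needed even when all the simple modules
are periodic. Finite generation can be replaced by a geometric
hypothesis: over a selfinjective algebra, a module of complexity one
with an open orbit is periodic, by results of Dade \cite{Dade} and Dugas
\cite{Dugas}.

We make no hypothesis on either the algebra or the module. Theorem
\ref{main} says that a module has complexity at most one if and only if
its syzygies, along an arithmetic progression, follow a dense orbit of a
rational map in a family of modules, the generic member of which is
eventually periodic with respect to an automorphism of the ground field.
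Along the way we show that a bounded Betti sequence is periodic outside
a set of Banach density zero.

We then ask whether these conclusions can be sharpened. In Section
\ref{exc} we show, using symmetric algebras, that the generic member
cannot be replaced by the module itself, and that the exceptional set
can be infinite in positive characteristic. Over $\mathbb{C}$ we do not
decide whether it is always finite, but we prove that this statement is
equivalent to the dynamical Mordell--Lang conjecture.

Over commutative local rings more has been expected. Eisenbud
\cite{Eisenbud} conjectured that a bounded minimal resolution eventually
has period two. The counterexamples of Gasharov and Peeva \cite{GP}
still have constant Betti numbers. Ramras \cite{Ramras} asked whether a
Betti sequence which does not tend to infinity is eventually constant,
and Avramov asked whether every Betti sequence is eventually
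nondecreasing (see \cite[Section 4.3]{Avramov}). To our knowledge both
questions have remained open, even for periodic modules. In Section
\ref{com} we show that the answers are negative. Up to a change of scale
and an additive constant, every periodic sequence satisfying one obvious
linear condition is the Betti sequence of a periodic module over a
commutative Artin Gorenstein local ring (Theorem \ref{commutative}).
That section is independent of Sections \ref{per} and \ref{exc}.

Several of the ideas we use have earlier sources. Module varieties were
applied to periodicity in \cite{Dade} and \cite{Dugas}, and syzygies
moving along an orbit in a curve occur in \cite{GP}, \cite{LS} and
\cite{Smith}. Special points of such an orbit were used in \cite{JS} to
produce irregular cohomology. Piontkovski \cite{Piontkovski} related
Hilbert series of graded algebras of linear growth to the dynamical
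Mordell--Lang conjecture, and also used its failure in positive
characteristic.

\section{Preliminaries}\label{pre}

Throughout, $k$ is a field and $\La$ is a finite dimensional
$k$-algebra. Modules are finitely generated left modules, and $D$ denotes
the $k$-dual. We fix a module $M$ with minimal projective resolution
$$\cdots \to P_2 \to P_1 \to P_0 \to M \to 0.$$
The \emph{Betti number} $\beta_n(M)$ is the number of indecomposable
summands of $P_n$. We write $\cx M \leq 1$ if these numbers are bounded,
or equivalently, if the syzygies $\Omega^n M$ have bounded dimension.
Two modules are \emph{projectively equivalent} if they become isomorphic
after adding projective summands.

For a ring automorphism $\phi$ of $\La$, let ${_\phi M}$ be $M$ with the
action $\lambda \cdot m = \phi(\lambda)m$. Following \cite{Bergh}, we
call $M$ \emph{$\phi$-periodic} if $M \simeq \Omega^p({_\phi M})$ for
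some $p \geq 1$, and \emph{eventually $\phi$-periodic} if one of its
syzygies is $\phi$-periodic. If $K$ is an extension field of $k$, then a
$k$-automorphism $\sigma$ of $K$ induces a ring automorphism of
$\La \otimes_k K$, which we also denote by $\sigma$. Extension of the
field preserves minimal projective resolutions, since the radical of
$\La$ generates a nilpotent ideal of $\La \otimes_k K$.

Suppose $k$ is algebraically closed, and let $\Rep_d$ be the affine
variety of $\La$-module structures on $k^d$. For a module $X$, let
$\Theta X$ be the kernel of the multiplication map
$\La \otimes_k X \to X$. It is projectively equivalent to $\Omega X$. If
$\bar{\La}$ is a complement of $k \cdot 1$ in $\La$, then
$\lambda \otimes x \mapsto \lambda \otimes x - 1 \otimes \lambda x$
identifies the vector space $\bar{\La} \otimes_k X$ with $\Theta X$.
Hence $\Theta$ defines a morphism $\Rep_d \to \Rep_{d(\dim \La -1)}$.

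For a fixed module $N$ and $X \in \Rep_d$, the groups
$\Ext^i_{\La}(X,N)$ are the cohomology groups of the standard complex
\begin{equation*}\label{standard}
\Hom_k(X,N) \xrightarrow{\partial^0_X} \Hom_k(\La \otimes_k X,N)
\xrightarrow{\partial^1_X} \Hom_k(\La^{\otimes 2} \otimes_k X,N)
\to \cdots . \tag{$\dagger$}
\end{equation*}
Its terms do not depend on $X$, and its differentials depend
polynomially on $X$. In particular $\dim_k \Ext^i_{\La}(X,N)$ is upper
semicontinuous on $\Rep_d$.

A set $S \subseteq \mathbb{N}$ has \emph{Banach density zero} if
$|S \cap I|/|I|$ tends to zero as the length of the interval $I$ tends
to infinity. We need the following theorem of Bell, Ghioca and Tucker.

\begin{theorem}[\cite{BGT}]\label{BGT}
Let $f$ be a continuous self-map of a Noetherian topological space, let
$x$ be a point and let $Y$ be a closed subset. Then
$\{ n \mid f^n(x) \in Y \}$ is the union of finitely many arithmetic
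progressions and a set of Banach density zero.
\end{theorem}

\section{Twisted periodicity}\label{per}

We start with the numerical form of periodicity, which holds over every
field.

\begin{proposition}\label{density}
Suppose $\cx M \leq 1$. Let $e_n = \dim_k \Ext^n_{\La}(M,N)$ for a
module $N$, or let $e_n = \beta_n(M)$. Then there is a periodic sequence
$(\bar{e}_n)$ such that $e_n \geq \bar{e}_n$ for $n \gg 0$, with equality
outside a set of Banach density zero.
\end{proposition}

\begin{proof}
The Betti numbers are a positive linear combination of the sequences
given by the simple modules $N$, so it suffices to treat the first case.
We may assume that $k$ is algebraically closed.

Let $\mathcal{X}$ be the set of projective equivalence classes of
modules, and call a subset closed if its preimage in every $\Rep_d$ is
closed. Since $\Theta$ is a morphism, the map $\Omega$ is continuous on
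$\mathcal{X}$. The classes of the syzygies of $M$ lie in the images of
finitely many $\Rep_d$, and so they form a Noetherian subspace. For each
$c \geq 1$ the condition $\dim_k \Ext^1_{\La}(X,N) \geq c$ defines a
closed subset of $\mathcal{X}$. By Theorem \ref{BGT}, the set
$\{ n \mid e_n \geq c \}$ is the union of a set of Banach density zero
and a finite union $A_c$ of infinite arithmetic progressions. It is
empty for large $c$. The number of $c$ with $n \in A_c$ agrees for large
$n$ with a periodic sequence $\bar{e}_n$, and this sequence has the
required properties.
\end{proof}

To go further we enlarge the field, which does not affect minimal
resolutions.

\begin{assumption}
In the rest of this section $k$ is uncountable and algebraically closed.
\end{assumption}

We wish to place the syzygies in one module variety by adding projective
summands. The next lemma shows that these summands can be kept bounded.
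Put $s(n) = \sum_{i<n} (-1)^i [P_i]$ in the Grothendieck group $K_0$ of
projective $\La$-modules.

\begin{lemma}\label{drift}
If $\cx M \leq 1$, then there is an element
$\gamma \in K_0 \otimes \mathbb{Q}$ such that $s(n) - n\gamma$ is
bounded.
\end{lemma}

\begin{proof}
Fix a simple module $S$, and put
$\chi_l(X) = \sum_{i<l} (-1)^i \dim_k \Ext^i_{\La}(X,S)$. The coordinate
of $s(n)$ belonging to $S$ is $\chi_n(M)$. Let $B$ be a bound for the
Betti numbers of $M$.

By (\ref{standard}), the function $\chi_l$ on $\Rep_d$ is a constant
plus or minus the rank of $\partial_X^{l-1}$. On an irreducible
component, this rank falls short of its generic value by at most
$\dim_k \Ext^{l-1}_{\La}(X,S)$. Therefore, if two syzygies of $M$ lie in
a common component, their values of $\chi_l$ differ by at most $B$ for
all $l$. Only finitely many components contain syzygies of $M$. Hence
there is an $n_0$ such that every $\Omega^n M$ with $n$ even shares a
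component with some $\Omega^{n'}M$, where $n' \leq n_0$ is even. For even
$n$ we have $\chi_l(\Omega^n M) = \chi_{n+l}(M) - \chi_n(M)$, and we
obtain
$$|\chi_{n+l}(M) - \chi_n(M) - \chi_l(M)| \leq (2n_0+1)B.$$
By Fekete's lemma, applied on the even integers, $\chi_n(M)$ differs
from a linear function of $n$ by a bounded amount. Its slope is the mean
value of $(-1)^i \dim_k \Ext^i_{\La}(M,S)$, which is rational by
Proposition \ref{density}.
\end{proof}

Next we realize a power of $\Omega$ as a rational map. Removing a
projective summand involves a choice, and we use an extra coordinate to
make all these choices in advance. By the module at a point of
$\Rep_d \times \mathbb{A}^1$ we mean its first coordinate.

\begin{proposition}\label{orbit}
Suppose $\cx M \leq 1$. Then there are integers $p,d \geq 1$, an open
subset $U$ of $Y = \Rep_d \times \mathbb{A}^1$, a morphism
$F \colon U \to Y$, a constructible subset $U_0 \subseteq U$ and points
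$y_n \in U_0$ for $n \geq 0$, with the following properties.
\begin{enumerate}
\item[(i)] $F(y_n) = y_{n+1}$, and the module at $y_n$ is the direct sum
of $\Omega^{pn}M$ and a projective module.
\item[(ii)] If $y$ is a point of $U_0$ over an algebraically closed
extension of $k$, then the module at $F(y)$ is projectively equivalent
to the $p$th syzygy of the module at $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\gamma$ as in Lemma \ref{drift} and an even $p$ with
$p\gamma \in K_0$. For a sufficiently large integer $b$ there are
projective modules $Q_n$ with $[Q_n] = s(pn) - pn\gamma + b[\La]$. Put
$X_n = \Omega^{pn}M \oplus Q_n$. The equality
$\dim M = \dim s(pn) + \dim \Omega^{pn}M$ shows that $\dim \gamma = 0$,
and then that all the $X_n$ have dimension $d = \dim M + b \dim \La$.

The module $\Theta^p X_n$ is the $p$th syzygy in a free resolution of
$X_n$ whose terms $L_i$ depend only on $d$. In the split Grothendieck
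group of all modules, Schanuel's lemma gives
\begin{align*}
[\Theta^p X_n] + \sum_{i<p} (-1)^i [L_i]
&= [\Omega^{p(n+1)}M] + s(pn+p) - s(pn) + [Q_n] \\
&= [X_{n+1}] + p\gamma .
\end{align*}
Consequently there are a projective module $P$ and an integer $a$, both
independent of $n$, such that
$\Theta^p X_n \oplus P \simeq X_{n+1} \oplus \La^a$.

For $x \in \Rep_d$, the modules $\Theta^p x \oplus P$ have a common
underlying vector space $E$. An element $\tau$ of $E^{a+d} = k^r$ defines
a $\La$-homomorphism $\iota \colon \La^a \to \Theta^p x \oplus P$ and a
linear map $k^d \to E$. Let $\Delta(x,\tau)$ be the determinant of their
sum $\La^a \oplus k^d \to E$. When it is nonzero, $\Coker \iota$ is
identified with $k^d$. This gives a point $f(x,\tau) \in \Rep_d$, whose
coordinates are polynomials divided by $\Delta$.

Call $(x,\tau)$ \emph{good} if $\Delta(x,\tau) \neq 0$ and $\iota$
splits. This is a constructible condition, and it implies that
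$f(x,\tau)$ is projectively equivalent to $\Omega^p x$. If $x \simeq X_n$,
then the good $\tau$ form a nonempty open subset of $k^r$, and for these
$f(x,\tau) \simeq X_{n+1}$. Write the set of pairs which are not good as
a finite union of locally closed sets, and let $\Phi_1, \dots, \Phi_l$ be
a list of defining equations for their closures. If $x \simeq X_n$ and
$(x,\tau)$ is not good, then there is an $i$ such that
$\Phi_i(x,\tau)=0$ while the polynomial $\Phi_i(x,-)$ is nonzero. For
otherwise the locally closed set containing $(x,\tau)$ would have a
nonempty open fibre over $x$, and this fibre would contain a good
$\tau$.

Let $L \geq 2$ exceed the degrees of $\Delta$, the $\Phi_i$ and the
numerators of $f$, and put $B = L(1+L^r)$. Define
$$\tau(u) = (u, u^L, \dots, u^{L^{r-1}}), \qquad
F(x,u) = \left( f(x,\tau(u)), u^B \right).$$
Let $U$ be the set where $\Delta(x,\tau(u)) \neq 0$, and let $U_0$ be
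the set where $(x,\tau(u))$ is good. Then (ii) holds.

Choose a point $x_0 \simeq X_0$, and a countable subfield $k_0$
containing its coordinates and the coefficients of all the polynomials
above. Let $z \in k$ be transcendental over $k_0$, and put
$y_0 = (x_0,z)$. Say that a point has \emph{height at most $h$} if its
coordinates are fractions of polynomials in $k_0[z]$ of degree at most
$h$, with a common denominator. We show by induction that
$y_n = F^n(y_0) = (x_n, z^{B^n})$ is defined, that $x_n \simeq X_n$, and
that $x_n$ has height at most some $h_n < B^n/L$. For $n=0$ take
$h_0=0$.

Suppose this holds for $n$. If $\Phi_i(x_n,-)$ is nonzero, then so is
the polynomial $\Phi_i(x_n,\tau(u))$ in $u$, since distinct monomials of
degree less than $L$ give distinct powers of $u$. After clearing
denominators, its coefficients are polynomials in $z$ of degree at most
$Lh_n < B^n$. It therefore does not vanish at $u = z^{B^n}$. Hence
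$y_n \in U_0$ and $x_{n+1} \simeq X_{n+1}$. Finally, the height of
$x_{n+1}$ is at most $Lh_n + L^rB^n < B^{n+1}/L$. This proves (i).
\end{proof}

A \emph{family of modules} over an irreducible variety $Z$ is a morphism
$Z \to \Rep_d$. If $K$ is an algebraic closure of the function field
$k(Z)$, then the generic point of $Z$ gives a module over
$\La \otimes_k K$, the \emph{generic member} of the family. We can now
prove the periodicity theorem.

\begin{theorem}\label{main}
The module $M$ has complexity at most one if and only if there are
integers $j \geq 0$ and $w \geq 1$, a family of modules over an
irreducible affine variety $Z$, a dominant rational self-map $f$ of $Z$,
and a point $z \in Z$ with a well defined forward orbit, such that the
following hold.
\begin{enumerate}
\item[(i)] For every $n \geq 0$, the module at $f^n(z)$ is the direct sum
of $\Omega^{j+wn}M$ and a projective module.
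\item[(ii)] A proper closed subset of $Z$ contains $f^n(z)$ only for $n$
in a set of Banach density zero.
\item[(iii)] The generic member $G$ is eventually $\sigma$-periodic,
where $\sigma$ is an automorphism of $K$ extending
$f^* \colon k(Z) \to k(Z)$. More precisely,
$$\Omega G \simeq \Omega^{w+1}({_\sigma G}).$$
\end{enumerate}
\end{theorem}

\begin{proof}
If (i) holds, then the modules $\Omega^{j+wn}M$ have bounded dimension.
So do all the syzygies, since $\dim \Omega X \leq \dim \La \cdot \dim X$
for every module $X$.

Conversely, suppose $\cx M \leq 1$ and apply Proposition \ref{orbit}.
Choose an infinite arithmetic progression $\{ a+qn \}_{n \geq 0}$ for
which the closure $Z$ of $\{ y_{a+qn} \}_{n \geq 0}$ is minimal. Every
infinite subprogression then has the same closure. The map $f = F^q$ is
defined on an open subset of $Z$ containing these points, and its image
is dense in $Z$. It therefore permutes the irreducible components of
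$Z$. A component containing $y_a$ must then contain the points of an
infinite subprogression, and so $Z$ is irreducible. With $z = y_a$,
$j = pa$ and $w = pq$ we obtain (i). Theorem \ref{BGT}, applied to the
orbit of $z$ with its subspace topology, gives (ii), because a proper
closed subset contains no infinite subprogression.

As $f$ is dominant, $k(Z)$ is a finite extension of $f^*k(Z)$. Hence
$f^*$ extends to an automorphism $\sigma$ of $K$. The points $y \in Z$
for which $y, F(y), \dots, F^{q-1}(y)$ all lie in $U_0$ form a dense
constructible set, so the generic point $\eta \in Z(K)$ has this
property. The module $G'$ at $f(\eta)$ is therefore projectively
equivalent to $\Omega^w G$. On the other hand, the matrices defining $G'$
are obtained by applying $\sigma$ to those defining $G$. Applying
$\sigma$ to the coordinates of $K^d$ thus gives an isomorphism
$G \simeq {_\sigma G'}$. Consequently $G$ is projectively equivalent to
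$\Omega^w({_\sigma G})$, and (iii) follows on taking syzygies.
\end{proof}

\begin{example}
Let $\La = k \langle x,y \rangle / (x^2, xy+qyx, y^2)$, where $q \neq 0$
is not a root of unity. For $b \in k$ the syzygy of $\La(x+by)$ is
$\La(x+qby)$, see \cite{LS}. For $M = \La(x+y)$ we may take for $Z$ the
affine line, with $f(b)=qb$ and $z=1$. In this case the effect of $\sigma$
on $G$ can also be obtained from an automorphism of $\La$ which rescales
$y$. That is the kind of twist considered in \cite{Bergh}.
\end{example}

\section{The exceptional set}\label{exc}

In this section $k$ is again arbitrary. We first show that the zeros of
a linear recurrence sequence can be recorded in the Betti numbers of a
module over a symmetric algebra.

\begin{proposition}\label{recurrence}
Let $h_n = uT^nw$, where $T$ is an invertible $s \times s$ matrix over
$k$, $u$ is a row and $w$ is a column. Put $\varepsilon_n = 1$ if
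$h_n=0$, and $\varepsilon_n = 0$ otherwise. Then there are a finite
dimensional symmetric $k$-algebra and a module $M$ over it such that
$$\beta_n(M) = 1 + \varepsilon_n + \varepsilon_{n+1}
\quad \text{for all } n \geq 1.$$
\end{proposition}

\begin{proof}
Let $B = k[x]/(x^2)$ and $C = k[y]/(y^2)$. Let $U$ be the
$B$-$C$-bimodule of rows of length $s$ over $B$, with $u'y = xu'T^{-1}$.
Let $V$ be the $C$-$B$-bimodule of columns of length $s$ over $B$, with
$yv' = v'x$. The pairing $\langle u',v' \rangle = x \sum_i u'_iv'_i$ is a
$B$-bimodule map $U \otimes_C V \to B$, since both
$\langle u'y,v' \rangle$ and $\langle u',yv' \rangle$ vanish. We may
therefore form the algebra
$$\Gamma = \begin{pmatrix} B & U \\ V & C \oplus (V \otimes_B U)
\end{pmatrix},$$
in which $u'v' = \langle u',v' \rangle$ and $v'u' = v' \otimes u'$, the
remaining products being determined by associativity. Let $e_1,e_2$ be
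the diagonal idempotents. The modules $\Gamma e_1$ and $e_1\Gamma$ are
free over $B$, and $\Gamma e_2$ and $e_2\Gamma$ are free over $C$. Hence,
for the symmetric algebra $\La = \Gamma \ltimes D\Gamma$, the module
$\La e_1$ is free over $B$ and $\La e_2$ is free over $C$.

Put $F_n = \La e_1 \oplus \La e_2 \oplus \La e_1$ and
$v = -(T^{-1}+1)w$. Let $F_n \to F_{n-1}$ be right multiplication by
$$d_n = \begin{pmatrix} x & uT^n & h_ne_1 \\ 0 & -y & v \\ 0 & 0 & x
\end{pmatrix}.$$
The equalities
$$(uT^{n+1})y = xuT^n, \qquad yv = vx, \qquad
\langle uT^{n+1},v \rangle = -(h_n+h_{n+1})x$$
give $d_{n+1}d_n = 0$. The complex is filtered by three complexes with
differentials $x$, $-y$ and $x$. These are exact by the freeness noted
above, so we have a projective resolution of $M = \Coker d_1$. Modulo the
radical of $\La$, the module $F_n$ has dimension three and $d_n$ has rank
$1-\varepsilon_n$. The formula follows.
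\end{proof}

\begin{corollary}\label{sharp}
\begin{enumerate}
\item[(i)] If $k^\times$ has an element of infinite order, then there is
a module of complexity one over a symmetric $k$-algebra which is not
eventually $\phi$-periodic for any ring automorphism $\phi$.
\item[(ii)] If $k$ has characteristic $\ell>0$ and is not algebraic over
$\mathbb{F}_\ell$, then there is a module over a symmetric $k$-algebra
whose Betti numbers are bounded but not eventually periodic.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $h_n = q^n - q^2$, where $q$ has infinite order. From
$n=1$ on, the Betti numbers are $2,2,1,1,1,\dots$. If $M$ were eventually
$\phi$-periodic, then taking cosyzygies would show that $\Omega M$ is
$\phi$-periodic, and this sequence would be periodic.

For (ii), take Lech's sequence $h_n = (1+q)^n - q^n - 1$ from
\cite{Lech}, with $q$ transcendental over $\mathbb{F}_\ell$. For
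$n \geq 1$ it vanishes precisely when $n$ is a power of $\ell$.
\end{proof}

We now turn to characteristic zero. Let $Z$ be an irreducible
quasi-projective complex variety, $f$ a dominant rational self-map, $z$ a
point with a well defined forward orbit, and $Y$ a closed subset. The
\emph{dynamical Mordell--Lang conjecture} asserts that the set
$\{ n \mid f^n(z) \in Y \}$ is always eventually periodic (see
\cite{Xie}).

\begin{theorem}\label{DML}
The following are equivalent.
\begin{enumerate}
\item[(i)] The dynamical Mordell--Lang conjecture holds.
\item[(ii)] For all modules $M,N$ over a finite dimensional
$\mathbb{C}$-algebra with $\cx M \leq 1$, the sequence
$\dim \Ext^n(M,N)$ is eventually periodic.
\item[(iii)] Every bounded Betti sequence over a finite dimensional
$\mathbb{C}$-algebra is eventually periodic.
\end{enumerate}
\end{theorem}

\begin{proof}
To deduce (ii) from (i), take the family in Theorem \ref{main} and apply
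the conjecture to the closed sets defined by $\dim \Ext^i(-,N) \geq c$,
for $1 \leq i \leq w$. Taking $N$ to be the sum of the simple modules
shows that (ii) implies (iii).

Assume (iii), and let $Z,f,z,Y$ be given. As the orbit $z_n = f^n(z)$ is
countable, it lies in an affine chart of the ambient projective space,
with coordinates $\xi_1, \dots, \xi_r$. The ideal of common denominators
of the rational functions $\xi_i \circ f$ vanishes at no $z_n$, and so
neither does a very general linear combination $f_0$ of its generators.
Thus there are polynomials $f_0, \dots, f_r$ with
$\xi_i(z_{n+1}) = f_i(z_n)/f_0(z_n)$ for all $n$. In the same way we find
a polynomial $g$ such that $g(z_n)=0$ if and only if $z_n \in Y$. Put
$\varepsilon_n = 1$ in this case, and $\varepsilon_n = 0$ otherwise.

Choose a bound for the degrees of these polynomials. Let $V$ be the
space of vectors $(u_m)$ indexed by the monomials $m$ in the $\xi_i$ up
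to this degree, and let $W$ be the similar space indexed by the monomials
$m \neq 1$. Put $v_n = (m(z_n))_m \in V$, and regard $g$ and the $f_i$ as
linear forms on $V$. For each $m \neq 1$ choose a factorization
$m = \xi_im'$, and define a product $V \times V \to W$ by
$$(uv)_m = f_0(v)u_m - f_i(v)u_{m'}.$$
This makes $\La = \mathbb{C} \oplus V \oplus W$ a graded algebra with
radical cube zero. The linear forms $u \mapsto (uv_n)_m$ are triangular
with respect to the degree of $m$. Hence $u \mapsto uv_n$ maps $V$ onto
$W$, with kernel $\mathbb{C}v_{n+1}$. It follows that
$$\mathbb{P} \colon \cdots \to \La \xrightarrow{\cdot v_1} \La
\xrightarrow{\cdot v_0} \La$$
is a minimal projective resolution of $M = \La/\La v_0$.

Let $N$ be the two dimensional right module on which $W$ acts as zero
and $v \in V$ acts as $g(v)$ times a fixed nonzero nilpotent matrix. Then
$\dim \Tor_n^{\La}(N,M) = \varepsilon_{n-1} + \varepsilon_n$ for
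$n \geq 1$. Regard $M$ as a module over
$$\Gamma = \begin{pmatrix} \La & 0 \\ N & \mathbb{C} \end{pmatrix},$$
and let $e$ be the first diagonal idempotent. The kernel of
$\Gamma e \otimes_{\La} \mathbb{P} \to \mathbb{P}$ is
$N \otimes_{\La} \mathbb{P}$. It lies in the radical, and its terms are
sums of copies of the simple projective module $\Gamma(1-e)$. The cone of
its inclusion is therefore a projective resolution of $M$ over $\Gamma$.
Reducing this cone modulo the radical, we find that the Betti numbers of
$M$ over $\Gamma$ are $1 + \varepsilon_{n-2} + \varepsilon_{n-1}$ for
$n \geq 2$.

By (iii) this sequence eventually has some period $p$. For large $n$, the
pair $(\varepsilon_n, n \bmod p)$ then determines its successor. There
are finitely many such pairs, so $(\varepsilon_n)$ is eventually
periodic.
\end{proof}

\section{Commutative algebras}\label{com}

In this section $k$ is an infinite field, and we fix an integer
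$p \geq 3$. A $p$-periodic sequence $(b_n)_{n \in \mathbb{Z}}$ is
identified with the element $b(t) = \sum_{n=0}^{p-1} b_nt^n$ of
$\mathbb{Q}[t]/(t^p-1)$.

Our plan is to start with a periodic direct sum of shifted Koszul
complexes, and to tensor it with modules for which all the homology sits
in the top or in the socle. A change of the module structure makes these
two parts cancel. A truncation of the following universal ring then
turns the resulting module into an algebra.

Let $b$ be a $p$-periodic sequence of positive integers. Take
$b_{n-1} \times b_n$ matrices $d_n$ with $d_{n+p} = d_n$, the entries of
$d_1, \dots, d_p$ being distinct variables of degree one. Let $C$ be the
polynomial ring over $k$ in these variables, modulo the entries of all
the products $d_nd_{n+1}$. The \emph{generic complex} of $b$ is
$$F \colon \cdots \to C^{b_{n+1}} \xrightarrow{d_{n+1}} C^{b_n}
\xrightarrow{d_n} C^{b_{n-1}} \to \cdots .$$
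Its dual $F^* = \Hom_C(F,C)$ is the generic complex of $(b_{-n})$, over
the same ring. We say that $F$ is \emph{exact in degree $j$} if every
cycle with coordinates in $C_j$ is a boundary.

Recall that an \emph{FI-module} is a functor from finite sets and
injections to $k$-vector spaces. By \cite[Theorem A]{CEFN}, every
submodule of a finitely generated FI-module is finitely generated.

\begin{lemma}\label{stable}
Given $b$ and $s$, the generic complex of $\lambda b$ is exact in all
degrees less than $s$ for every sufficiently large integer $\lambda$.
\end{lemma}

\begin{proof}
For a finite set $I$, let $F(I)$ be the generic complex of $|I|b$, over
the ring $C(I)$. Index the basis of its $n$th term by
$I \times \{1, \dots, b_n\}$. For $I' \subseteq I$, setting to zero all
basis vectors and all variables which involve an index outside $I'$ gives
a ring map $C(I) \to C(I')$ and a chain map $F(I) \to F(I')$. We denote
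both by $\pi$.

Fix $n$ and $j$. The duals of the degree $j$ parts of the modules
$F(I)_n$ form an FI-module. It is a submodule of the FI-module obtained
in the same way from the polynomial rings, without relations. The latter
is finitely generated, since the product of a basis vector and a monomial
of degree $j$ involves at most $2j+1$ elements of $I$. Hence the duals of
the degree $j$ parts of $H_n(F(I))$ form a finitely generated FI-module.
To see that it vanishes on large sets, it suffices to show that $\pi$
induces zero in homology whenever $I' \neq I$.

Let $z = (z_v)$ be a cycle in $F(I)_n$, and let $a$ be a row index of
$d_n$ lying outside $I'$. Lifting the $z_v$ to the polynomial ring, we
have an identity
$$\sum_v d_n[a,v] z_v = \sum_\rho g_\rho \rho,$$
where $\rho$ runs over the defining relations. For a column index $v$
lying inside $I'$, differentiate this identity with respect to
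$d_n[a,v]$, and pass to $C(I')$. The left side becomes $\pi(z_v)$. Two
kinds of relations involve this variable. The relations
$(d_{n-1}d_n)[a',v]$ have derivative $d_{n-1}[a',a]$, which is killed by
$\pi$. The relations $\rho_c = (d_nd_{n+1})[a,c]$ have derivative
$d_{n+1}[v,c]$. We obtain
$$\pi(z_v) = \sum_c \pi(d_{n+1}[v,c]) \, \pi(g_{\rho_c}).$$
The elements $g_{\rho_c}$ do not depend on $v$, so $\pi(z)$ is a
boundary.
\end{proof}

We next describe the cancellation. Let $W$ be a finite dimensional
$C$-module, with a vector space decomposition $W = T \oplus W'$ and a
subspace $S \subseteq W'$ such that $C_1W \subseteq W'$ and $C_1S = 0$.
Write $w_T$ for the component of $w \in W$ in $T$. For a linear map
$\omega \colon C_1 \otimes_k T \to S$, define a new action of the
variables by
$$x * w = xw + \omega(x \otimes w_T).$$
Then $x*(x'*w) = xx'w$ for all $x,x' \in C_1$. Since $C$ is defined by
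quadratic relations, we get a $C$-module $W_\omega$. The elements of
degree at least two act as before, and the action on $W'$ is unchanged.

Let $H_n^T$ be the space of cycles of $F \otimes_C W$ lying in
$T^{b_n}$, and let $H_n^S$ be the image of $S^{b_n}$ in
$H_n(F \otimes_C W)$. If $H_n(F \otimes_C W) = H_n^T \oplus H_n^S$ for
all $n$, then we define the \emph{defect} of $W$ to be
$$\sum_{n=0}^{p-1} \left( \dim H_n^T - \dim H_{n-1}^S \right) t^n
\in \mathbb{Q}[t]/(t^p-1).$$
The defect is additive on direct sums.

\begin{lemma}\label{cancel}
If the defect of $W$ is defined and equal to zero, then
$F \otimes_C W_\omega$ is exact for all $\omega$ in a nonempty Zariski
open set.
\end{lemma}

\begin{proof}
The complex is periodic, so exactness is an open condition, and it is
enough to find one $\omega$. Consider the exact sequence
$0 \to W' \to W_\omega \to T \to 0$, in which $C_1$ acts as zero on $T$.
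We must make all the connecting maps
$$\partial_\omega \colon T^{b_n} \to H_{n-1}(F \otimes_C W')$$
bijective. By the long exact sequence for $\omega=0$, the map
$\partial_0$ has kernel $H_n^T$ and cokernel $H_{n-1}^S$. The difference
$\partial_\omega - \partial_0$ is induced by the map
$\omega_n \colon T^{b_n} \to S^{b_{n-1}}$ with matrix entries
$\omega(d_n[a,v] \otimes -)$. The entries of $d_1, \dots, d_p$ form a
basis of $C_1$, and so $\omega_1, \dots, \omega_p$ can be any linear
maps. Choose $\omega_n$ to vanish on a complement of $H_n^T$ and to
induce an isomorphism $H_n^T \to H_{n-1}^S$. Then $\partial_\omega$ is
bijective.
\end{proof}

To control the defect we use modules with pure resolutions. Let
$Q = k[x_1, \dots, x_c]$, and let $\mathbb{K}$ be the Koszul complex on
the variables. Eisenbud and Schreyer \cite[Theorem 0.1]{ES} proved that
for all integers $e_0 < \cdots < e_c$ there is a nonzero graded
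$Q$-module $X$ of finite length such that $\Tor_i^Q(k,X)$ is concentrated
in degree $e_i$ for every $i$. By \cite{HK}, its Betti numbers $\beta_i$
are proportional to $\prod_{l \neq i} |e_l - e_i|^{-1}$. For
$0 \leq j < c$ and $h \geq 1$, let $X(j,h)$ be such a module for the
sequence
$$0, 1, \dots, j, \; j+1+h, \dots, c+h.$$
The module $X = X(j,h)$ is generated in degree zero and has its socle in
degree $h$, so $X = X_0 \oplus \cdots \oplus X_h$. The homology
$H_i(\mathbb{K} \otimes_Q X)$ is represented by cycles with coordinates
in $X_0$ when $i \leq j$, and in $X_h$ when $i>j$. Put
$$\delta_X(t) = \sum_{i \leq j} \beta_it^i - \sum_{i>j} \beta_it^{i+1},$$
and note that $\delta_X(-1) = \sum_i (-1)^i\beta_i = 0$.

Suppose that $b(t) = (1+t)^cm(t)$, where the $m_n$ are nonnegative
integers. Take the direct sum, over all $n \in \mathbb{Z}$, of $m_n$
copies of $\mathbb{K}$ placed in homological degrees $n, \dots, n+c$.
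This is a $p$-periodic complex with ranks $b_n$ and linear entries. It is
therefore equal to $F \otimes_C Q$ for a graded homomorphism $C \to Q$.
In this way $X$ becomes a $C$-module. With $T = X_0$, $W' = X_{>0}$ and
$S = X_h$, its defect is $m(t)\delta_X(t)$.

\begin{example}
Let $p=3$, $c=5$ and $m(t)=1$, so that the ranks $b_n$ repeat the pattern
$11,10,11$. The Betti numbers of $X = X(2,2)$ are proportional to
$2,7,7,7,7,2$. Thus $\delta_X$ is proportional to
$$2 + 7t + 7t^2 - 7t^4 - 7t^5 - 2t^6,$$
which is divisible by $t^3-1$. By Lemma \ref{cancel}, the complex
$F \otimes_C X_\omega$ is exact for a suitable $\omega$.
\end{example}

To pass from modules to rings we must be able to cancel any given defect.
Let $A$ be the quotient of $\mathbb{Q}[t]$ by the product of the
$t - \zeta$, where $\zeta$ runs over the complex $p$th roots of unity
other than $-1$. The element $1+t$ is invertible in $A$, and we put
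$\rho_X = \delta_X/(1+t)^c \in A$. A set of vectors \emph{positively
spans} a real vector space if every vector is a nonnegative linear
combination of them.

\begin{lemma}\label{cone}
There are an integer $c$ and finitely many modules $X = X(j,h)$ such
that the elements $\rho_X$, together with $-t$, positively span
$A \otimes \mathbb{R}$.
\end{lemma}

\begin{proof}
Put $u = (1+t)^{-1}$. We first show that $-t, u, u^2, \dots, u^L$
positively span for some $L$. If not, then by compactness there is a
nonzero real linear form $\varphi$ which is nonnegative on $-t$ and on
all $u^i$ with $i \geq 1$. Write
$\varphi(g) = \sum_\zeta \varphi_\zeta g(\zeta)$ with
$\varphi_\zeta \in \mathbb{C}$. The power series
$$\sum_{i \geq 1} \varphi(u^i)z^i
= \sum_\zeta \frac{\varphi_\zeta z}{1+\zeta-z}$$
has nonnegative coefficients, and its poles are the numbers $1+\zeta$
with $\varphi_\zeta \neq 0$. By Pringsheim's theorem, one of its poles of
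smallest modulus is real and positive. But for $\zeta \neq 1$ the number
$1+\zeta$ is not real and has modulus less than $2$. Hence
$\varphi(g) = \varphi_1g(1)$, and this form has opposite signs on $u$ and
$-t$, a contradiction.

Now take $c = 2L$, and let $L \leq j < c$. As $h$ tends to infinity, the
product $\prod_{l \neq i}|e_l - e_i|$ is asymptotic to
$i!\,(j-i)!\,h^{c-j}$ when $i \leq j$, and grows like $h^{j+1}$ when
$i>j$. Since $c-j < j+1$, suitable positive multiples of
$\delta_{X(j,h)}$ converge to $(1+t)^j$. The same multiples of
$\rho_{X(j,h)}$ converge to $u^{c-j}$. A finite positively spanning set
remains so after a small perturbation, so it suffices to take $h$ large.
\end{proof}

We are now ready to construct the rings.

\begin{theorem}\label{commutative}
Let $(a_n)$ be a $p$-periodic sequence of integers. If $p$ is even,
assume that $\sum_{n=0}^{p-1}(-1)^na_n = 0$. Then there are a finite
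dimensional commutative Gorenstein local $k$-algebra $\La$, a
$\La$-module $M$, and integers $\lambda \geq 1$ and $\mu$, such that
$\Omega^pM \simeq M$ and
$$\beta_n(M) = \lambda a_n + \mu \quad \text{for all } n \geq 0.$$
\end{theorem}

\begin{proof}
Take $c$ and the modules $X = X(j,h)$ from Lemma \ref{cone}, and choose
$s \geq p$ larger than all the integers $h$ which occur. By assumption,
$a(t)$ is divisible by $(1+t)^c$ in $\mathbb{Q}[t]/(t^p-1)$. Add a large
constant sequence to a quotient, and clear denominators. This gives a
sequence $m$ of positive integers such that $b = (1+t)^cm$ has the form
$b_n = \lambda a_n + \mu$. After replacing $m$ by a multiple, we may
assume by Lemma \ref{stable} that the generic complex $F$ of $b$ and its
dual $F^*$ are exact in all degrees less than $s$.

For $0 \leq r \leq s$, let $C_{\leq r} = C/C_{>r}$. The homology of
$F \otimes_C C_{\leq r}$ is concentrated in degree $r$, and there are
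exact sequences
$$0 \to C_0^{b_{n+r}} \to \cdots \to C_{r-1}^{b_{n+1}} \to C_r^{b_n}
\to H_n(F \otimes_C C_{\leq r}) \to 0.$$
With $T=0$ and $S = C_r$, the defect of $C_{\leq r}$ is therefore
$-tg_r(t)b(t)$, where
$$g_r(t) = \sum_{i=0}^r (-1)^i (\dim C_{r-i}) \, t^{-i}.$$

Consider the additive submonoid of $A$ generated by the elements $\rho_X$
and the elements $-tg_r$ with $0 \leq r < s$. These generators are
rational, and they positively span since $g_0=1$. The monoid thus
contains a negative multiple of each generator, and so it is a group. The
coefficient of $t^{-r}$ in $g_r$ is $\pm 1$, so by induction this group
contains $t^{1-r}$ for $0 \leq r < s$. As $s \geq p$, it contains all the
powers of $t$, and in particular it contains $tg_s$. Consequently there
is a finite direct sum $J_0$ of copies of the modules $X$, and of the
modules $C_{\leq r}$ with $r<s$, such that
$$\delta(t) = \sum_X \delta_X - t(1+t)^c \Big( g_s + \sum_r g_r \Big)$$
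vanishes in $A$. Here the sums run over the summands of $J_0$. Also
$\delta(-1)=0$, so $\delta$ vanishes modulo $t^p-1$.

Put $W = C_{\leq s} \oplus J_0$, with $T$, $W'$ and $S$ the sums of the
subspaces specified for the summands. Its defect is $m(t)\delta(t) = 0$.
Since $\mathbb{K}$ is selfdual, $F^* \otimes_C Q$ is also a direct sum of
shifted Koszul complexes, with multiplicities $t^{-c}m(t^{-1})$. The same
computation shows that the defect of $W$ with respect to $F^*$ is
$t^{-c}m(t^{-1})\delta(t) = 0$. As $k$ is infinite, Lemma \ref{cancel}
gives one $\omega$ for which both $F \otimes_C W_\omega$ and
$F^* \otimes_C W_\omega$ are exact.

Next we make $W_\omega$ into a ring. It is the sum of its submodules
$C_{\leq s}$ and $J = C_s \oplus J_0$, which intersect in $C_s$. Indeed,
the action on $C_{\leq s} \subseteq W'$ is unchanged, and $J$ is a
submodule because it contains $S$. The elements of $C_s$ act on
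$W_\omega$ as they do on $W$, and $J_0$ is concentrated in the degrees
$0, \dots, s-1$. Hence $C_sJ = 0$. It follows that
$\{ (x,-x) \mid x \in C_s \}$ is an ideal in the trivial extension
$C_{\leq s} \ltimes J$. The quotient $R$ is a finite dimensional
commutative local $C$-algebra, and addition gives an isomorphism
$R \simeq W_\omega$ of $C$-modules.

Finally, let $\La = R \ltimes DR$, a commutative Gorenstein local algebra.
The complex $F \otimes_C \La$ is the direct sum of $F \otimes_C R$ and
$F \otimes_C DR \simeq D(F^* \otimes_C R)$, and so it is exact. It is
$p$-periodic, and the entries of its differentials are nilpotent. It
therefore gives a minimal free resolution of
$M = \Coker(d_1 \otimes \La)$, with Betti numbers $b_n$.
\end{proof}

\begin{remark}
The condition for even $p$ cannot be omitted. Over a local algebra $\La$,
an isomorphism $\Omega^pM \simeq M$ with $p$ even gives
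$$\dim \La \cdot \sum_{n=0}^{p-1}(-1)^n\beta_n(M)
= \dim M - \dim \Omega^pM = 0.$$
\end{remark}

Taking $p=3$ and the sequence $1,0,0,1,0,0,\dots$, we obtain the answer to
the questions of Ramras and Avramov.

\begin{corollary}\label{answer}
Over every infinite field there is a commutative Artin Gorenstein local
algebra with a module of period three whose Betti numbers are bounded,
but neither eventually constant nor eventually nondecreasing.
\end{corollary}

In particular, the period two predicted in \cite{Eisenbud} cannot be
restored by twisting with an automorphism. We do not know whether the
exceptional set in Proposition \ref{density} can be infinite for the
Betti numbers of a module over a commutative algebra.

\begin{thebibliography}{CEFN}

\bibitem[Avr]{Avramov} L.\ L.\ Avramov, \emph{Infinite free resolutions},
in Six lectures on commutative algebra, Progr.\ Math.\ 166,
Birkh\"auser, 1998, 1--118.

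\bibitem[BGT]{BGT} J.\ P.\ Bell, D.\ Ghioca, T.\ J.\ Tucker, \emph{The
dynamical Mordell--Lang problem for Noetherian spaces}, Funct.\ Approx.\
Comment.\ Math.\ 53 (2015), 313--328; arXiv:1401.6659.

\bibitem[Ber]{Bergh} P.\ A.\ Bergh, \emph{Twisted support varieties},
arXiv:0708.3917.

\bibitem[CEFN]{CEFN} T.\ Church, J.\ S.\ Ellenberg, B.\ Farb, R.\ Nagpal,
\emph{FI-modules over Noetherian rings}, Geom.\ Topol.\ 18 (2014),
2951--2984.

\bibitem[Dad]{Dade} E.\ C.\ Dade, \emph{Algebraically rigid modules}, in
Representation theory II, Lecture Notes in Math.\ 832, Springer, 1980,
195--215.

\bibitem[Dug]{Dugas} A.\ Dugas, \emph{On periodicity in bounded
projective resolutions}, arXiv:1203.2408.

\bibitem[Eis]{Eisenbud} D.\ Eisenbud, \emph{Homological algebra on a
complete intersection, with an application to group representations},
Trans.\ Amer.\ Math.\ Soc.\ 260 (1980), 35--64.

\bibitem[EiS]{ES} D.\ Eisenbud, F.-O.\ Schreyer, \emph{Betti numbers of
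graded modules and cohomology of vector bundles}, J.\ Amer.\ Math.\ Soc.\
22 (2009), 859--888.

\bibitem[Eno]{Enomoto} H.\ Enomoto, \emph{A counterexample to the
periodicity conjecture for finite-dimensional algebras},
arXiv:2609.09732.

\bibitem[GaP]{GP} V.\ N.\ Gasharov, I.\ V.\ Peeva, \emph{Boundedness
versus periodicity over commutative local rings}, Trans.\ Amer.\ Math.\
Soc.\ 320 (1990), 569--580.

\bibitem[HeK]{HK} J.\ Herzog, M.\ K\"uhl, \emph{On the Betti numbers of
finite pure and linear resolutions}, Comm.\ Algebra 12 (1984),
1627--1646.

\bibitem[JoS]{JS} D.\ A.\ Jorgensen, L.\ M.\ \c{S}ega, \emph{Nonvanishing
cohomology and classes of Gorenstein rings}, Adv.\ Math.\ 188 (2004),
470--490.

\bibitem[Lec]{Lech} C.\ Lech, \emph{A note on recurring series}, Ark.\
Mat.\ 2 (1953), 417--421.

\bibitem[LiS]{LS} S.\ Liu, R.\ Schulz, \emph{The existence of bounded
infinite $D$Tr-orbits}, Proc.\ Amer.\ Math.\ Soc.\ 122 (1994),
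1003--1005.

\bibitem[Pio]{Piontkovski} D.\ Piontkovski, \emph{Algebras of linear
growth and the dynamical Mordell--Lang conjecture}, arXiv:1706.06470.

\bibitem[Ram]{Ramras} M.\ Ramras, \emph{Sequences of Betti numbers}, J.\
Algebra 66 (1980), 193--204.

\bibitem[Smi]{Smith} S.\ P.\ Smith, \emph{Some finite-dimensional
algebras related to elliptic curves}, in Representation theory of
algebras and related topics, CMS Conf.\ Proc.\ 19, 1996, 315--348.

\bibitem[Xie]{Xie} J.\ Xie, \emph{Around the dynamical Mordell--Lang
conjecture}, arXiv:2307.05885.

\end{thebibliography}

\end{document}
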